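\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}

\title[Moduli of objects in Fukaya categories]{Moduli of objects in Fukaya categories of Weinstein 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an arbitrary Weinstein $4$-manifold, presented as a Lefschetz fibration. The objects of its Fukaya--Seidel category, and the proper modules over its wrapped Fukaya category, are parametrised by Maurer--Cartan schemes over $\Z$. We cut these schemes into pieces which agree, up to affine spaces and general linear groups, with products of representation schemes of surface groups. It follows that every object in characteristic $p$ lifts to characteristic zero, that the number of points over $\F_q$ is a polynomial in $q$, and that every irreducible component is unirational over $\Q$. As applications, the existence of a non-zero proper module does not depend on the ground field, the integral Floer cohomology of any two Lagrangian spheres in $X$ is torsion-free, and all components of Brill--Noether loci of stable sheaves on $\mathbb{P}^2$ are unirational.
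\end{abstract}

\maketitle

\section{Introduction}

This paper is about the spaces which parametrise objects in the Fukaya category of a Weinstein $4$-manifold $X$. When $X$ is a plumbing of cotangent bundles of surfaces, Etg\"u and Lekili \cite{EL} described the wrapped Fukaya category $\W(X)$ by a derived version of the multiplicative preprojective algebra of \cite{CBS}. They pointed out that multiplicative quiver varieties thereby become moduli spaces of objects. For a general $X$, Legendrian surgery \cite{EN,EL} still produces equations for such moduli spaces, but says little about their solutions. In high dimensions no general answer should be expected: local systems on $Q$ give objects on $T^*Q$, and $\pi_1(Q)$ can be any finitely presented group.

We show that dimension four is different. For \emph{every} $X$, the moduli spaces are assembled from those which already occur for cotangent bundles of closed oriented surfaces. This places strong restrictions on their geometry and arithmetic.

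Let us fix notation. By \cite{GP}, after a deformation $X$ is the total space of an exact Lefschetz fibration. Let $F$ be the fibre, $\Delta_1,\dots,\Delta_m$ a distinguished basis of thimbles, and $V_1,\dots,V_m\subset F$ the vanishing cycles, oriented and equipped with the bounding spin structure. We work over $\Z$ with trivial background class. Everything is graded by $\Z/2$, or alternatively by $\Z$ if we are given a trivialisation of $TF$ for which the $V_a$ have Maslov class zero.

Let $\A$ be the directed $A_\infty$-category of the vanishing cycles, numbered so that $\hom(V_a,V_b)=0$ for $a<b$. The Floer cohomology of two such curves is a free abelian group, so we may take $\A$ to be minimal. The thimbles generate the Fukaya--Seidel category $\W(X,F)$ and span a copy of $\A$ in it. Moreover, $\W(X)$ is the quotient of $\W(X,F)$ by the linking discs of the stop (see \cite[Sec.~18]{Se} and, for integer coefficients, the generation, stop removal and gluing theorems of \cite{GPS}). Consequently, the proper modules over $\W(X)$ are the twisted complexes over $\A$ which become zero in the Fukaya category of $F$. Closed oriented exact Lagrangians with local systems are examples.

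For a tuple $W=(W_1,\dots,W_m)$ of finitely generated free graded abelian groups, consider the affine scheme over $\Z$
\[
M(W)=\Big\{\delta\in\Big(\bigoplus_{a>b}HF^*(V_a,V_b)\otimes\Hom(W_a,W_b)\Big)^1\ :\ \sum_d\mu^d(\delta,\dots,\delta)=0\Big\}.
\]
Its points are twisted complexes $(\bigoplus_aV_a\otimes W_a,\delta)$. Over a field, every twisted complex is isomorphic to one of these. Let $M^\circ(W)\subset M(W)$ be the open subscheme of those which become zero on $F$, that is, of proper $\W(X)$-modules. Our main result is the following.

\begin{thm}\label{main}
For every $X$, every Lefschetz fibration on it and every $W$, the schemes $Y=M(W)$ and $Y=M^\circ(W)$ have the following properties.
\begin{enumerate}
\item[(i)] If $\K$ is algebraically closed of characteristic $p>0$, every point of $Y(\K)$ lifts to a complete discrete valuation ring $\OO$ of characteristic zero with residue field $\K$.
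\item[(ii)] There is a polynomial $P$ with $|Y(\F_q)|=P(q)$ for all prime powers $q$.
\item[(iii)] Every irreducible component of $Y_\Q$, with its reduced structure, is unirational over $\Q$.
\item[(iv)] If $Y$ is not empty, it has a point over $\Z$.
\end{enumerate}
\end{thm}

No smoothness, stability or genericity is assumed, and no prime is excluded. Here are three consequences.

\begin{cor}\label{fields}
\textup{(a)} If $\W(X)$ has a non-zero proper module over one field, then it has a proper module over $\Z$ which stays non-zero over every field. In particular $SH^*(X;\K)\ne0$ for all fields $\K$.

\textup{(b)} Over an algebraically closed field of characteristic zero, every twisted complex $N$ with $\Hom^1(N,N)=0$ is defined over $\Q$. This applies to all exceptional and all $2$-spherical objects.
\end{cor}

\begin{thm}\label{torsion}
For any two Lagrangian spheres $S,S'$ in a Weinstein $4$-manifold, $HF^*(S,S';\Z)$ is torsion-free. The same holds for wrapped Floer cohomology if one or both are replaced by Lagrangian discs with Legendrian boundary.
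\end{thm}

The spheres are not assumed to be matching cycles, or to be compatible with the Weinstein structure in any way. The last consequence is obtained through mirror symmetry.

\begin{cor}\label{BN}
In the moduli space of Gieseker stable sheaves on $\mathbb{P}^2_{\mathbb C}$ with any fixed Chern character, every irreducible component of every Brill--Noether locus $\{E: h^0(E)\ge r\}$ is unirational.
\end{cor}

\begin{rmk}
The restriction on dimension is essential. On the cotangent bundle of the lens space $L(5,1)$, the non-trivial rank one local systems are rigid $\Z$-graded objects which are not defined over $\Q$. Floer theory of spheres in dimension six is sensitive to the characteristic \cite{SW}, and Cor.~\ref{fields}(a) fails for the prime-localised domains of \cite{LSy}. In dimension four, torsion does occur for non-rigid objects, as in the linearised contact homology computations of \cite{LN,BC}.

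Our method concerns proper modules. We do not decide whether vanishing of $SH^*(X;\F_p)$ implies vanishing of $SH^*(X;\Q)$.
\end{rmk}

\begin{rmk}
Decompositions into tori and affine spaces are known for several particular moduli spaces of this kind: augmentation varieties of Legendrian links \cite{HR}, suitably generic character varieties of punctured surfaces \cite{Me}, and braid varieties \cite{CGGS}. Counts of extensions in Fukaya categories of surfaces are related to skein theory in \cite{Ha}. In general one cannot pass to complete flags as in these decompositions, and surface groups must be allowed as building blocks.

Our proof is an induction on rank which only ever compares three subspaces at a time. Two of its ingredients are borrowed. Step~2 in Sec.~\ref{reduction} is the classical reduction step for tame matrix problems, of the kind which underlies the classification of objects on surfaces in \cite{HKK}. The sign carried by three lines in a plane is familiar from spectral networks \cite{GMN}.
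\end{rmk}

In Section \ref{foams} we prove the analogue of Thm.~\ref{main} for local systems on certain branched surfaces. This part is linear algebra. In Section \ref{curves} we attach such a branched surface to a list of vanishing cycles, check the signs, and deduce Thm.~\ref{main}. Section \ref{applications} contains the applications.

\section{Local systems on foams}\label{foams}

\subsection{Uniform schemes}

All schemes are of finite type over $\Z$. We call $Y$ \emph{uniform} if it has properties (i)--(iv) of Thm.~\ref{main}, with $\OO$ a finite extension of the Witt vectors of $\K$.

A \emph{block} is a product of an affine space and general linear groups. A \emph{test ring} is a local ring or $\Z$. A morphism $Y'\to Y$ is \emph{elementary} if there is a block $B$ such that, for every test ring $R$, the fibre over every point in the image of $Y'(R)$ is isomorphic to $B_R$. It is an \emph{elementary cover} if moreover $Y'(R)\to Y(R)$ is onto for every test ring.

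\begin{lem}\label{transfer}
\textup{(a)} Let $Y_i\to Y$ be finitely many elementary morphisms whose images partition $Y(\K)$ for every field $\K$. If all $Y_i$ are uniform, so is $Y$.

\textup{(b)} If $Y'\to Y$ is an elementary cover, then $Y'$ is uniform if and only if $Y$ is.

\textup{(c)} Blocks are uniform, and so are products of uniform schemes.
\end{lem}
\begin{proof}
In (a), every field-valued point comes from some $Y_i$, and every component of $Y_\Q$ is dominated by a component of some $(Y_i)_\Q$. This gives (i), (iii) and (iv). The number $|Y(\F_q)|=\sum_i|Y_i(\F_q)|/|B_i(\F_q)|$ is a rational function of $q$ with integer values at all prime powers, hence a polynomial.

In (b), one direction is (a). For the other, triviality over local rings shows that $Y'$ is Zariski locally $Y\times B$, which gives (ii) and (iii). Property (i) follows from the smoothness of $B$, and (iv) is part of the definition. Part (c) is clear.
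\end{proof}

Blocks will arise as follows. Suppose $T_1,\dots,T_r$ are diagrams of finitely generated free abelian groups, pairwise non-isomorphic over $\Q$. Suppose that the groups $\Hom(T_i,T_j)$ commute with base change and that each $\Hom(T_i,T_i)$ is the sum of $\Z$ and a nilpotent ideal. Then the endomorphism ring of $\bigoplus T_i^{m_i}$ is the sum of $\prod\mathrm{Mat}_{m_i}(\Z)$ and a nilpotent ideal. Hence its automorphism group scheme is a block.

\begin{lem}\label{surface}
For a closed oriented surface $\Sigma_g$, the scheme $\Hom(\pi_1\Sigma_g,\GL_n)$ is uniform.
\end{lem}
\begin{proof}
We may assume $g\geq1$. Property (iv) is trivial, and (iii) holds because this variety is irreducible and $\Q$-rational \cite{RBC}. For $G=\GL_n(\F_q)$, the number of points is $|G|^{2g-1}\sum_\chi\chi(1)^{2-2g}$ by the formula of Frobenius. This is a rational function of $q$ by \cite{Gr}, which gives (ii).

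For (i), we must show that the fibre over $\Q$ is dense. If $g=1$, the fibre over $\K$ is irreducible \cite{MT}. Simultaneously diagonalisable pairs are therefore dense in it, and they lift. If $g\ge2$, the fibres have dimension $(2g-1)n^2+1$ in every characteristic \cite{LSh}. The product of commutators takes values in $\mathrm{SL}_n$, so the scheme is locally cut out of $\GL_n^{2g}$ by $n^2-1$ equations. It is thus a relative complete intersection, and so is flat over $\Z$.
\end{proof}

\subsection{Webs and foams}

A \emph{web} is a finite oriented trivalent graph without sources or sinks. Circles without vertices are allowed, and count as edges. At each vertex, the half-edge which is alone in its direction is called \emph{thick}. The other two are \emph{thin}, and are labelled \emph{sub} and \emph{quotient}. A \emph{representation} of a web consists of a local system of finitely generated free modules on each edge, and a short exact sequence
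\[ 0\to E_{\mathrm{sub}}\to E_{\mathrm{thick}}\to E_{\mathrm{quot}}\to0 \]
at each vertex.

A \emph{curve} in a web is a closed oriented edge path, up to rotation, which is not a proper power. A curve $\gamma$ and a sign $\eps$ define a representation $E(\gamma,\eps)$ over $\Z$. Its fibre on an edge has a basis given by the passages of $\gamma$ through that edge. The maps at the vertices identify consecutive passages, and one of these identifications is multiplied by $\eps$. In characteristic zero, $E(\gamma,1)$ and $E(\gamma,-1)$ are not isomorphic. Indeed, the product of the determinants of the short exact sequences, with exponents $\pm1$ according to the direction of the thick half-edge, does not depend on bases and changes sign with $\eps$.

\begin{definition}
A \emph{foam} $\Phi$ is obtained from finitely many compact connected oriented surfaces, the \emph{facets}, by gluing disjoint closed intervals of their boundaries in triples. The resulting intervals are the \emph{seams}. In each triple one interval is thick, and the other two are thin and labelled sub and quotient. The boundary orientation of the thick interval is opposite to those of the thin ones.

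A \emph{representation} of $\Phi$ consists of a local system of finitely generated free modules on each facet and a short exact sequence of local systems along each seam.
\end{definition}

The parts of the boundaries of the facets outside the seams form a web $\partial\Phi$, whose vertices are the ends of the seams. Representations of $\Phi$ restrict to $\partial\Phi$.

A \emph{boundary condition} declares each component of $\partial\Phi$ to be \emph{framed} or \emph{free}, and specifies a finite set of distinct curves $\gamma$ in the framed part, with signs $\eps(\gamma)$. A \emph{weight} $w$ assigns non-negative integers $n_f$ to the facets and $m_\gamma$ to these curves, subject to two conditions. At each seam $s$, the thick rank $n_s$ is the sum of the two thin ranks. On each framed edge, the rank of the adjacent facet equals the rank of
\[ E_w=\bigoplus_\gamma E(\gamma,\eps(\gamma))^{m_\gamma}. \]
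The weight is \emph{closed} if the rank on every free edge is zero. Put
\begin{equation}\label{theta}
\Theta(w)=\sum_f\chi(f)\,n_f-\sum_sn_s+\sum_{\eps(\gamma)=+1}m_\gamma .
\end{equation}
We call the boundary condition \emph{admissible} if $\Theta(w)$ is even for all closed weights $w$.

Let $\Rep(\Phi,w)$ be the scheme of representations with ranks $n_f$, together with a \emph{framing} (an isomorphism with $E_w$ on the framed boundary) and a basis at one point of each facet. Using more base points multiplies this scheme by a block. By Lem.~\ref{transfer} this does not affect uniformity, so we shall add and forget base points without comment.

\subsection{Reduction to surfaces}\label{reduction}

\begin{thm}\label{foamthm}
If the boundary condition is admissible, $\Rep(\Phi,w)$ is uniform for every weight $w$.
\end{thm}
\begin{proof}
\emph{Step 0: Removing facets of rank zero.}
Delete all facets of rank zero and all curves of multiplicity zero. If a seam loses exactly one thin side, its exact sequence is an isomorphism, and we glue the other two sides into an oriented surface. This does not change the moduli problem. A closed weight of the new foam extends by zero to a closed weight of the old one. It has the same $\Theta$, because gluing along an interval lowers the Euler characteristic by one. So admissibility is preserved, and we may assume that all ranks are positive.

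Suppose there are seams. Let $n$ be the largest rank of a facet meeting a seam, and let $f$ be such a facet. Then $f$ is thick at all its seams, and their thin sides have rank less than $n$. In Steps 1 and 2 we replace $f$ by facets of smaller rank. By induction on $n$, and on the number of facets of rank $n$ meeting a seam, this reduces the theorem to foams without seams.

\medskip
\emph{Step 1: Replacing $f$ by strips.}
We draw disjoint arcs in $f$ with endpoints in the interiors of its seams. First draw an arc parallel to each interval of $\partial f\cap\partial\Phi$. Next draw an arc, with both ends on one seam, around each circle of $\partial f\cap\partial\Phi$. These arcs cut off rectangular and annular collars. Finally, cut the remainder into discs, each bordered by at most three arcs. Every seam of $f$ contains an endpoint of an arc.

Thicken the arcs to strips and discard the rest of $f$. This gives a foam $\Phi_1$ in which each strip is a facet with two short seams. Discarding a rectangular collar changes neither the boundary web nor the moduli problem. Discarding a disc bordered by $r\le3$ arcs creates a new boundary component, which we call a \emph{necklace}. It consists of $r$ thick edges, joined cyclically by $r$ pairs of thin edges. Discarding an annular collar replaces a circle by a necklace with $r=1$.

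On a disc, a representation of $\Phi$ gives a module $V$ with $r\le3$ direct summands $U_1,\dots,U_r$. Over a field, by the solution of the three subspace problem, $(V;U_1,\dots,U_r)$ is a direct sum of the following tuples, with unique multiplicities:
\begin{itemize}
\item the $2^r$ tuples with $\dim V=1$;
\item for $r=3$, a plane with three lines spanned by vectors with $e_1+e_2+e_3=0$.
\end{itemize}
These are defined over $\Z$, and the automorphism group of any sum of them is a block. A one-dimensional tuple restricts to $E(\gamma,+1)$, where $\gamma$ goes once around the necklace. The three lines restrict to a single curve going twice around, through
\[ U_1\to V/U_2\leftarrow U_3\to V/U_1\leftarrow U_2\to V/U_3\leftarrow U_1 . \]
This path carries $e_1$ to $-e_3$, then to $e_2$, then to $-e_1$. So its sign is $-1$. All these curves are distinct, and none is a proper power. We declare the necklace framed, with these curves and signs.

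Choose a sum $T$ of the above tuples for the disc. A representation on the disc together with an isomorphism of its tuple with $T$ is the same thing as a framing of the necklace by the restriction of $T$. Indeed, the framing is exactly what is needed to glue in the constant tuple $T$.

An annular collar of a framed circle of sign $\eps$ has scalar holonomy $\eps$. We treat it as a disc with $r=1$, except that both curves of the necklace get the sign $\eps$. The old framing of the circle contributes a factor $\GL_n$. If the circle is free, we leave the necklace free. To extend a representation over the collar one must then give the parallel transport of $V$ along the missing piece of seam. This is an isomorphism of two short exact sequences which is prescribed on the sub and the quotient, so the choices form an affine space.

Thus for each choice of the types $T$, the scheme of points of $\Rep(\Phi,w)$ with isomorphisms of their tuples to $T$ has two properties. It maps to $\Rep(\Phi,w)$ by an elementary morphism, and these images partition the field-valued points as $T$ varies. It is also an elementary cover of $\Rep(\Phi_1,w_1)$ for the corresponding weight $w_1$.

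We check admissibility. In any weight of $\Phi_1$, two strips ending on the same old seam have the same rank, namely the sum of the thin ranks. Since $f$ is connected, all strips have one rank $n'$. Hence a closed weight $w_1'$ of $\Phi_1$ induces a closed weight $w'$ of $\Phi$. Counting cells relative to the seams gives
\[ \chi(f)-\#\{\text{seams of }f\}=\#\{\text{discs}\}-\#\{\text{strips}\}. \]
Each strip, with its two seams, contributes $-n'$ to $\Theta(w'_1)$. The curves at an annular collar contribute the same before and after. So $\Theta(w_1')-\Theta(w')$ is the sum, over the discs, of the number of one-dimensional summands minus $n'$. This is $-2$ times the number of two-dimensional summands, so it is even.

\medskip
\emph{Step 2: Splitting the strips.}
A strip carries a module $V$ with two summands $U,U'$, one from each seam. Replace the strip by four parallel strips, which are to carry
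\[ V_{00}=U\cap U',\quad V_{01}=U/V_{00},\quad V_{10}=U'/V_{00},\quad V_{11}=V/(U+U'). \]
Replace its two seams by four, corresponding to the exact sequences
\begin{equation}\label{four}
\begin{aligned}
&V_{00}\to U\to V_{01},&\qquad&V_{10}\to V/U\to V_{11},\\
&V_{00}\to U'\to V_{10},&&V_{01}\to V/U'\to V_{11}.
\end{aligned}
\end{equation}
The thick sides of the new seams are the thin sides of the old ones. In particular the new strips have rank less than $n$. Do this for every strip and call the result $\Phi_2$.

A path along a side of an old strip enters by one of two thin edges and leaves by one of two thin edges. These four possibilities correspond to the four new strips. So curves in $\partial\Phi_1$ and $\partial\Phi_2$ are in bijection, and the boundary condition carries over. A closed weight of $\Phi_2$ induces one of $\Phi_1$ by adding the ranks of the four strips, and $\Theta$ is unchanged. Thus $\Phi_2$ is admissible.

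Fix the ranks of the $V_{ij}$. Consider the scheme of points of $\Rep(\Phi_1,w_1)$ together with an isomorphism of each $(V;U,U')$ to the standard triple
\[ \Big(\bigoplus V_{ij};\ V_{00}\oplus V_{01},\ V_{00}\oplus V_{10}\Big), \]
where the $V_{ij}$ have bases. It maps to $\Rep(\Phi_1,w_1)$ by an elementary morphism, and the images partition the field-valued points as the ranks vary. If it is not empty, the ranks define a weight $w_2$, and we claim that it is an elementary cover of $\Rep(\Phi_2,w_2)$.

To lift a point of $\Rep(\Phi_2,w_2)$, we must first attach the standard triple to the old thin facets. This means splitting the four sequences \eqref{four}, and the splittings form an affine space. We must then lift the framing on each framed side of the strip. Such a lift is a matrix whose blocks $V_{ij}\to V_{i'j'}$ vanish unless $i'\le i$ and $j'\le j$. The framings of $U$, $V/U$, $U'$ and $V/U'$ prescribe the diagonal blocks consistently, and each prescribes one further block. The remaining block $V_{11}\to V_{00}$ is arbitrary. This proves the claim.

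By Lem.~\ref{transfer}, it now suffices to treat the foams $\Phi_2$. Applying Step 0 to them does not affect the facets of rank $n$, so the induction proceeds.

\medskip
\emph{Step 3: No seams.}
The scheme is a product over the facets. Consider one facet, of genus $g$ and rank $n$. Its framed circles have prescribed holonomy $\pm1$. If it has a free circle, its representation scheme is a block.

Otherwise, assign $1$ to this facet and to its boundary curves, and $0$ to everything else. This is a closed weight. If there are $b_\pm$ circles of sign $\pm1$, it has
\[ \Theta=(2-2g-b_+-b_-)+b_+ . \]
By admissibility $b_-$ is even, so the product of the boundary holonomies is $1$. The scheme is therefore $\Hom(\pi_1\Sigma_g,\GL_n)$ times a block, and Lem.~\ref{surface} applies.
\end{proof}

\section{Twisted complexes of vanishing cycles}\label{curves}

Until the last paragraph of this section, complexes are $\Z/2$-graded complexes of finitely generated free modules.

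\subsection{A combinatorial model for the fibre}\label{model}

Attaching $1$-handles to $F$ changes neither $M(W)$ nor $M^\circ(W)$. So we may assume that $F$ has connected boundary and genus $g\ge2$. Every exact simple closed curve is then non-separating.

Choose a trivalent spine $\Gamma\subset F$ and orient it without sources or sinks. (Join a new vertex to all the vertices and follow an Euler circuit.) The arcs dual to the edges generate $\W(F)$. The three arcs around a vertex form an exact triangle. If the arcs are co-oriented by the edges, the odd morphism in this triangle is the one between the two thin edges. This determines the labels sub and quotient, and makes $\Gamma$ a web. Put $s_v=1$ if the thin half-edges at $v$ are incoming, and $s_v=-1$ otherwise.

By a \emph{sequence} we mean a short exact sequence $C=(C_0\to C_1\to C_2)$ of complexes. We write its six-term cohomology sequence as $(H_i)_{i\in\Z/6}$, with $H_{c+3k}=H^k(C_c)$, and say that the arrow $H_i\to H_{i+1}$ has \emph{index} $i$. Connecting maps are defined by lifting and applying $d$. A sequence over $\Z$ is \emph{standard} if it is a direct sum of sequences whose middle term is $\Z$ or $\Z\xrightarrow{1}\Z$, in either parity. Two standard sequences which are isomorphic over some field are isomorphic over $\Z$, by the Krull--Schmidt theorem.

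The category $\W(F)$ is the homotopy colimit over $\Gamma$ of $A_2$-categories (\cite{GPS}, cf.\ \cite{HKK}). Its proper modules therefore form the corresponding homotopy limit, which is the following DG-category $\D$. An object consists of a sequence $C_v$ for each vertex, whose terms are attached to the half-edges at $v$, and a quasi-isomorphism $y_e:C_e^-\to C_e^+$ for each edge, from the complex at its tail to that at its head. The morphism complexes are
\[ \bigoplus_v\hom_{\mathrm{filt}}(C_v,D_v)\oplus\bigoplus_e\hom(C_e^-,D_e^+)[-1], \]
where $\hom_{\mathrm{filt}}$ consists of the maps of middle terms which preserve the subcomplexes. The Yoneda functor embeds the Fukaya category of closed exact curves in $\D$.

The cohomology $H(U)$ of an object $U$ with standard sequences is a representation of a web $\Gamma^\sharp$. This web has a \emph{cohomology edge} $(e,k)$ for each edge $e$ and $k\in\Z/2$, which carries $H^k(C_e^\pm)$. It has an \emph{arrow edge} $(v,i)$ for each vertex $v$ and $i\in\Z/6$, which carries the image of the arrow of index $i$. Its vertices express exactness at the terms $H_i$. We orient $(e,0)$ along $e$ and $(e,1)$ against $e$. The cohomology edges around $v$ then point alternately in and out, and this determines the orientations of the arrow edges. The shift of grading is an involution of $\Gamma^\sharp$ which reverses all orientations.

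Let $V$ be an oriented exact simple closed curve with a spin structure, in minimal position with respect to the dual arcs. The Floer differentials between $V$ and the arcs vanish. Near a vertex, each segment of $V$ joins two of the three arcs, and the corresponding arrow matches its two endpoints up to sign. Hence $V$ is represented by an object with standard sequences, and
\begin{equation}\label{band}
H(V)=E(\gamma_V,\pm1),
\end{equation}
where $\gamma_V$ is the path traced by $V$. This path is not a proper power, because $V$ is simple. It differs from its shift, because $V$ is not freely homotopic to its reverse.

\subsection{Complexes with two filtrations}

We need two facts from homological algebra. The first says that there is no obstruction to passing from cohomology back to cochains.

\begin{lem}\label{extend}
Let $C,D$ be standard sequences, with scalars extended to a ring $R$.

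\textup{(a)} Fix a morphism of their six-term sequences, and chain maps $f_0:C_0\to D_0$ and $f_2:C_2\to D_2$ inducing it on the outer terms. The morphisms of sequences $(f_0,f_1,f_2)$ inducing it form a non-empty affine space, whose dimension depends only on $C$ and $D$.

\textup{(b)} If $C\cong D$, the isomorphisms inducing a given isomorphism of six-term sequences form a block which depends only on $C$.
\end{lem}
\begin{proof}
Split the sequences as modules, and let $\theta_C,\theta_D$ be the off-diagonal parts of the differentials. The unknown is the off-diagonal entry $h:C_2\to D_0$ of $f_1$, subject to
\[ dh-hd=f_0\theta_C-\theta_Df_2 . \]
The right side is closed and vanishes on cohomology. Each complex is the sum of its cohomology and a contractible complex, so a solution exists.

The difference between $H(f_1)$ and the required map factors as
\[ H(C_1)\to H(C_2)\xrightarrow{u}H(D_0)\to H(D_1), \]
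since all images in the six-term sequences are direct summands. Subtracting from $h$ a chain map which induces $u$ removes this difference. Two solutions differ by a chain map $C_2\to D_0$ for which the above composite vanishes, and these form a free module defined over $\Z$. This proves (a).

For (b), the isomorphisms $f_0$ inducing a given map on cohomology form a block, with general linear factors coming from the coboundaries. The same is true of $f_2$. Now apply (a).
\end{proof}

A \emph{grid} is a $3\times3$ diagram $(K_{ij})_{0\le i,j\le2}$ of complexes whose rows and columns are sequences. Here $i$ is the horizontal coordinate. Equivalently, it is a complex $K_{11}$ with two subcomplexes, whose four graded pieces $K_{00},K_{20},K_{02},K_{22}$ are free. We write $u_{ij}$ for a generator belonging to the piece $K_{ij}$.

Place $H^k(K_{ij})$ at the point $(i+3k,j)$ of
\[ \Z^2/\langle(3,-3),(6,0)\rangle . \]
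The six-term sequences of the rows and columns become the horizontal and vertical lines. With their images, they form a representation of a web, the \emph{grid web}, in which curves are closed lattice paths with alternately horizontal and vertical steps. The index of a horizontal arrow starting at $(i,j)$ is $i$, for the representative with $0\le j\le2$. The index of a vertical arrow is defined symmetrically.

We shall use $24$ curves in the grid web. There are $18$ unit \emph{squares}, named by their lower left corners. There are $6$ \emph{staircases}, named by $c\in\Z/6$; the staircase $c$ runs through the six points with $i+j\in\{c,c+1\}$.

\begin{lem}\label{grids}
Over a field, every grid is a direct sum, with unique multiplicities, of contractible complexes $\Z\xrightarrow{1}\Z$ placed in one graded piece and of the following twelve grids, in either parity. The cohomology of each is $E(\gamma,\eps)$ as shown, up to the translation by $(3,0)$ caused by the choice of parity.
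\[
\begin{array}{l|l|c}
\text{grid}&\gamma&\eps\\\hline
u_{00};\quad u_{20};\quad u_{02};\quad u_{22}&\text{squares }(0,0);\ (1,0);\ (0,1);\ (1,1)&+\\
du_{20}=u_{00};\quad du_{22}=u_{02}&\text{squares }(2,0);\ (2,1)&+\\
du_{02}=u_{00};\quad du_{22}=u_{20}&\text{squares }(0,2);\ (1,2)&+\\
du_{22}=u_{02}+u_{20},\ du_{02}=u_{00}=-du_{20}&\text{square }(2,2)&-\\
du_{22}=u_{00}&\text{staircase }0&+\\
du_{22}=u_{02}+u_{20}&\text{staircase }1&-\\
du_{02}=du_{20}=u_{00}&\text{staircase }2&-
\end{array}
\]
Call such a direct sum over $\Z$ a \emph{standard grid}. Its rows and columns are standard sequences, and its automorphism group is a block.
\end{lem}
\begin{proof}
After splitting off contractible summands, the differentials of the four graded pieces vanish. The components $K_{22}\to K_{02}\oplus K_{20}\to K_{00}$ of $d$ then form a representation of the anticommutative square. If its diagonal composite is non-zero, the four-dimensional projective-injective representation splits off. Otherwise we have a module over an algebra with radical square zero, whose separated quiver consists of two copies of $A_3$ and isolated vertices. This gives the eleven entries other than $du_{22}=u_{00}$.

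It remains to normalise the component $K_{22}\to K_{00}$ of $d$. Filtered changes of basis alter it by arbitrary maps which factor through the outgoing differential of $K_{22}$ or the incoming differential of $K_{00}$. So we may assume that it only connects one-dimensional summands. Diagonalising it gives the twelfth entry.

The curves, and the rows and columns, are read off directly. Let us check the negative signs. For the square $(2,2)$, the connecting maps anticommute. For the staircase $1$, we have $[u_{02}]=-[u_{20}]$ in $H(K_{11})$. For the staircase $2$, the group $H(K_{11})$ is generated by $u_{02}-u_{20}$. All other arrows match generators without signs.

For each entry, the endomorphism ring is the sum of $\Z$ and a nilpotent ideal. To see that morphisms commute with base change, it suffices to show that the morphism complexes between entries have free cohomology. Each entry lifts to a bounded $\Z$-graded complex of projective modules over the commutative square, indecomposable over any field. This algebra is derived equivalent to the quiver $D_4$. For a Dynkin quiver, the graded morphisms between two indecomposables lie in a single degree. Their dimension is thus the absolute value of an Euler characteristic, and does not depend on the field.
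\end{proof}

\subsection{The foam of a twisted complex}

Fix $\kappa\in\Z/2$ and a function $z$ from the edges of $\Gamma$ to $\Z/2$. For a curve $\gamma$ in $\Gamma^\sharp$, let $z(\gamma)$ be the sum of $z$ along $\gamma$. Let $\nu(\gamma)$ count its passages through arrow edges $(v,i)$ with $s_v=-1$, and let $\rho(\gamma)$ count those with $i=5$. Set
\begin{equation}\label{sign}
\eps(\gamma)=(-1)^{1+\nu(\gamma)+\kappa\rho(\gamma)+z(\gamma)} .
\end{equation}
This is invariant under the shift. Indeed, the parity $k$ changes exactly at arrows of index $2$ or $5$, so the total number of such passages is even.

\begin{prop}\label{combinatorial}
Let $U_1,\dots,U_m$ be objects of $\D$ with standard sequences. Suppose $H(U_a)=E(\gamma_a,\eps(\gamma_a))$, where $\gamma_a$ differs from its shift and the signs are given by \eqref{sign}. Let $\widetilde M$ be the scheme of twisted complexes $(\bigoplus U_a\otimes W_a,\delta)$ in $\D$ with $\delta$ strictly decreasing $a$. Then $\widetilde M$ and its open subscheme of zero objects are uniform.
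\end{prop}

By the definition of $\D$, such a twisted complex is obtained by adding strictly triangular terms to the differentials and to the maps $y_e$ of the direct sum. In other words, it is a filtered object
\[ 0=N_0\subset N_1\subset\dots\subset N_m,\qquad N_a/N_{a-1}=U_a\otimes W_a, \]
together with a splitting of the filtration on the underlying filtered modules at each vertex.

We record the filtration by a graph $\Lambda$ with trivalent vertices $1,\dots,m$ and edges $\lambda_0,\dots,\lambda_m$ and $\ell_1,\dots,\ell_m$. At the vertex $a$, the sub edge is $\lambda_{a-1}$, the quotient edge is $\ell_a$, and the outgoing thick edge is $\lambda_a$. The edges $\lambda_0$, $\lambda_m$ and $\ell_a$ each have a univalent end. Define $\Lambda^\sharp$ in the same way as $\Gamma^\sharp$.

Now form $\Gamma^\sharp\times\Lambda^\sharp$. Remove the open squares which are products of two arrow edges, and truncate the corners which are products of two trivalent vertices. Divide by the simultaneous shift, which preserves the product orientation. The result is a foam $\Phi$ whose facets are discs.

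Over an edge $e$ of $\Gamma$ and an edge $\lambda$ of $\Lambda$ there are two thick facets. They carry the cohomology at $e$ of the object $N_a$ or $U_a\otimes W_a$ attached to $\lambda$. The thin facets carry the images of arrows in six-term sequences. We call the arrows coming from vertices of $\Gamma$ horizontal, and those coming from vertices of $\Lambda$ vertical.

The boundary of $\Phi$ consists of a grid web for each pair of vertices $(v,a)$, and a copy of $\Gamma^\sharp$ for each univalent end of $\Lambda$. We frame each grid web with the $24$ curves and signs of Lem.~\ref{grids}. We frame the end of $\ell_a$ with $\gamma_a$ and its shift, both with sign $\eps(\gamma_a)$, and call these the \emph{end curves}. The ends of $\lambda_0$ and $\lambda_m$ are free.

\begin{lem}\label{parity}
This boundary condition is admissible.
\end{lem}
\begin{proof}
Fix a closed weight. Curves, and the arrows on them, are counted with their multiplicities, and congruences are modulo $2$. In all the grid webs together, let there be $\sigma$ squares and $h$ staircases, and let $b$ of these curves have negative sign.

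Let $r$ be the sum of the ranks of the thick facets, where a facet over $(e,\lambda)$ is counted once for each trivalent end of $\lambda$. In a six-term sequence, the ranks of the images add up to half the sum of the ranks of the terms. Hence the thick facets and the horizontal image facets together cancel, in \eqref{theta}, against the seams over vertices of $\Gamma$. The vertical image facets contribute $r/2$, and the seams over vertices of $\Lambda$ contribute $-r$. Counting corners gives $2r=4\sigma+6h$. So $h$ is even, and if $b'$ denotes the number of end curves of positive sign,
\begin{equation}\label{count}
\Theta=-r/2+(\sigma+h-b)+b'\equiv h/2+b+b' .
\end{equation}

We use two matching conditions, which come from the thin facets.
\begin{enumerate}
\item[(V)] For each $e$, $a$ and $j$, the number of vertical arrows of index $j$ in the column belonging to $e$ is the same at the two ends of $e$.
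\item[(H)] For each $v$ and $i$, the number of horizontal arrows of index $i$ in the grid webs over $v$ is congruent to the number of passages of end curves through $(v,i)$.
\end{enumerate}
For (H), note that an interior edge of $\Lambda$ is counted twice and that the weight vanishes at the free ends.

Column $i$ at $v$ belongs to an incoming half-edge exactly when $s_v(-1)^i=1$. By (V), the sum of $s_v(-1)^{i+j}$ over all vertical arrows, with starting points $(i,j)$, is zero. A square contributes $0$ to this sum, and the staircase $c$ contributes $3s_v(-1)^c$. Therefore
\begin{equation}\label{half}
h/2=\#\{\text{staircases with }s_v(-1)^c=1\}.
\end{equation}

Next, each of the $24$ curves satisfies
\begin{equation}\label{local}
[\text{its sign is negative}]+[\text{it is a staircase with $c$ even}]\equiv\#\{\text{its vertical arrows of index }5\},
\end{equation}
where a bracket is $1$ if the statement holds and $0$ otherwise. Indeed, both sides are odd precisely for the squares $(2,2)$ and $(5,2)$ and the staircases $5$, $0$ and $1$. By symmetry, \eqref{local} also holds with horizontal arrows. By (V), the sum of its right side over all curves is even. Using the horizontal version and (H), we get $\sum\rho(\gamma)\equiv0$, where the sum is over the end curves.

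A square has two horizontal arrows and a staircase has three. So replacing ``$c$ even'' by ``$c$ odd'' in \eqref{local} adds the number of horizontal arrows to the right side. Make this replacement at the vertices with $s_v=-1$, and sum over all curves. By \eqref{half}, (V) and (H),
\[ b+h/2\equiv\sum\nu(\gamma). \]

Finally, the sum of the ranks in a six-term sequence is even. Adding this up over the vertices of $\Lambda$ shows that the end curves pass through each edge of $\Gamma$ an even number of times. Thus $\sum z(\gamma)\equiv0$. By \eqref{sign} we now have $b'\equiv\sum\nu(\gamma)$, and \eqref{count} is even.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{combinatorial}]
A point of $\widetilde M$ gives a grid for each $(v,a)$, by restricting $N_{a-1}\to N_a\to U_a\otimes W_a$ to $v$. Over a field, this grid is isomorphic to a unique standard grid $K_{v,a}$. Only finitely many families $\tau=(K_{v,a})$ occur. For each of them, let $Y_\tau$ be the scheme of points of $\widetilde M$ together with isomorphisms of their grids to the $K_{v,a}$. By Lem.~\ref{grids}, the morphisms $Y_\tau\to\widetilde M$ are elementary, and their images partition the field-valued points. Whether $N_m$ is a zero object depends only on $\tau$. So it suffices to show that $Y_\tau$ is uniform.

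Forgetting the splitting of the filtration is an elementary cover $Y_\tau\to Y'_\tau$. A point of $Y_\tau'$ is a way of gluing the fixed grids, and consists of the following.
\begin{itemize}
\item For each $v$ and each $\lambda\ne\lambda_0,\lambda_m$, an isomorphism $x_{v,\lambda}$ between the rows at the two ends of $\lambda$. At the univalent end of $\ell_a$ we use the sequence of $U_a\otimes W_a$ at $v$.
\item For each $e$ and $a$, a morphism $y_{e,a}$ between the columns at the two ends of $e$.
\end{itemize}
There are two conditions. Under the identifications $x$, the quotient component of $y_{e,a}$ is the given map $y_e$ of $U_a\otimes W_a$, and its sub component is the middle component of $y_{e,a-1}$. (For $a=1$ the sub terms are zero.) It follows inductively that the $y_{e,a}$ are quasi-isomorphisms.

Let $Z_\tau$ be the scheme of families of isomorphisms $(\bar x_{v,\lambda},\bar y_{e,a})$ of the corresponding six-term sequences which satisfy the same conditions. Then $Y'_\tau\to Z_\tau$ is an elementary cover. To see this, first lift all the $\bar x$ by Lem.~\ref{extend}(b). The rows concerned are isomorphic over $\Z$, because $\tau$ occurs over some field. Then lift $\bar y_{e,1},\bar y_{e,2},\dots$ in turn. At each stage the conditions prescribe exactly the outer components, so Lem.~\ref{extend}(a) applies. The fibre is an iterated torsor under vector groups over a block, hence is a block.

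Finally, $\tau$ and $W$ determine a weight $w$, and $\Rep(\Phi,w)$ is $Z_\tau$ times the choices of bases. Indeed, the $\bar x$ and $\bar y$ are the parallel transports along the seams and thin facets, expressed in the framings. The conditions on them say that the holonomy around each thick facet without a free side is trivial. By Lem.~\ref{parity} and Thm.~\ref{foamthm}, $Z_\tau$ is uniform, and hence so is $Y_\tau$.
\end{proof}

\subsection{Spin structures}

We must still compare \eqref{sign} with the signs of Floer theory. The following argument avoids any choice of orientation conventions.

\begin{lem}\label{spin}
There are $\kappa$ and $z$ such that $H(V)=E(\gamma_V,\eps(\gamma_V))$ for every oriented exact simple closed curve $V\subset F$ with the bounding spin structure.
\end{lem}
\begin{proof}
Smooth $\Gamma$ to a train track. Its direction extends to a nowhere vanishing vector field on $F$. The curve $V$ runs parallel or antiparallel to this field, except for a half turn at each arrow of index $2$ or $5$. The turns of index $5$ pass through one of the two normal directions, and those of index $2$ through the other. So $\rho(\gamma_V)$ is the rotation number of $V$ modulo $2$.

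The mapping class group of $F$ is generated by the twists along the Humphries curves $c_0,\dots,c_{2g}$ \cite[Sec.~4.4]{FM}, which we take to be exact and orient arbitrarily. The curves $c_1,\dots,c_{2g}$ form a basis of $H_1(F;\Z/2)$, and $c_0,c_1,c_3$ bound a pair of pants. The rotation numbers of these three have odd sum, by the Poincar\'e--Hopf theorem. Hence $\kappa\rho+z$ can take arbitrary values on the Humphries curves. Choose $\kappa$ and $z$ so that the lemma holds for them.

The mapping class group acts transitively on oriented non-separating curves, and isotopic exact curves are Hamiltonian isotopic. It therefore suffices to show that if the lemma holds for $V$ and $V'$, then it holds for $\tau_V^{\pm1}V'$. We use Seidel's exact triangle (\cite[Sec.~17]{Se}, cf.\ \cite{Ab} for $\Z/2$-graded surfaces). It says that, since $V$ has the bounding spin structure,
\[ \tau_VV'\cong\mathrm{Cone}\big(\mathrm{ev}:HF^*(V,V')\otimes V\to V'\big) \]
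over any field.

Let $U$ be the object of $\D$ representing $\tau_VV'$, with the sign in \eqref{band} changed if necessary so that \eqref{sign} holds. The change is invisible in characteristic $2$. So over $\overline\F_2$ there is a twisted complex on $(U,V',V)$ which is a zero object and whose component from $V$ to $V'$ is the evaluation map. By Prop.~\ref{combinatorial} it lifts to a ring $\OO$ of characteristic zero. By Nakayama's lemma the lift is a zero object. Since $HF^*(V,V';\Z)$ is free, its component from $V$ to $V'$ is again given by a basis of Floer cohomology. Hence $U\cong\mathrm{Cone}(\mathrm{ev})\cong\tau_VV'$ over the fraction field of $\OO$, and no change of sign took place. The inverse twist is treated in the same way, using the coevaluation map.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
By Lem.~\ref{spin}, Prop.~\ref{combinatorial} applies to objects $U_a$ representing the $V_a$. Their directed DG-category has finitely generated free morphism complexes with free cohomology. By homological perturbation \cite[Sec.~1i]{Se}, it is $A_\infty$-isomorphic to the direct sum of $\A$ and a contractible complex with zero products. Directedness makes this isomorphism polynomial on Maurer--Cartan elements. Thus $\widetilde M$ is $M(W)$ times an affine space, compatibly with the loci of zero objects. Lem.~\ref{transfer} finishes the proof for $\Z/2$-gradings.

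For $\Z$-gradings, use bounded $\Z$-graded complexes throughout, with each $y_e$ of a fixed even degree determined by the trivialisation of $TF$. Lem.~\ref{extend} and Lem.~\ref{grids} hold with the same proofs, with long exact sequences in place of six-term sequences. The foam $\Phi$ is replaced by a covering of it, in which only finitely many facets have non-zero rank. We remove the others as in Step 0. The curves of the boundary condition are closed lifts of the previous ones, with the same signs. A closed weight projects to a closed weight of $\Phi$ with the same $\Theta$. So admissibility follows from Lem.~\ref{parity}, and the rest of the argument is unchanged.
\end{proof}

\section{Applications}\label{applications}

\subsection{Fields of definition}

\begin{proof}[Proof of Cor.~\ref{fields}]
In (a), the hypothesis says that $M^\circ(W)$ is non-empty for some $W\neq0$. By Thm.~\ref{main}(iv) it has a point over $\Z$. This twisted complex is non-zero over every field, because $W\ne0$. So $\W(X;\K)\neq0$. Wrapped Floer cohomology is a unital module over $SH^*(X;\K)$, which is therefore non-zero as well.

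In (b), regard $N$ as a point of $M(W)_\K$ and consider the family of complexes $\hom(N,N')$ as $N'$ varies. Since $\Hom^1(N,N)=0$, the identity of $N$ extends to a family of closed morphisms on a Zariski neighbourhood. These are isomorphisms on a smaller neighbourhood. By Thm.~\ref{main}(iii), rational points are dense in $M(W)_\K$, so this neighbourhood contains one.
\end{proof}

\subsection{Floer cohomology of spheres}

Here we use $\Z/2$-gradings.

\begin{lem}\label{rigid}
Let $N$ be a twisted complex over $\Z$ with $\Hom^1(N,N;\F_p)=0$. Then $\Hom^*(\Delta_a,N)$ has no $p$-torsion, for every $a$.
\end{lem}
\begin{proof}
Hurwitz moves give a distinguished basis whose first thimble is $\Delta_a$, so we may assume $a=1$. Over $\K=\overline\F_p$, the object $N$ is isomorphic to a point of some $M(W)$. Lift this point to a twisted complex $\widetilde N$ over $\OO$, by Thm.~\ref{main}(i).

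The reduction to $\K$ of the finite free complex $\hom(N_\OO,\widetilde N)$ has no odd cohomology. Hence all its even classes lift to $\OO$. In particular the isomorphism over $\K$ lifts, and the lift is an isomorphism by Nakayama's lemma. By directedness, $\Hom^*(\Delta_1,\widetilde N)=W_1\otimes\OO$. So $\Hom^*(\Delta_1,N)\otimes\OO$ is free.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{torsion}]
Regard $S$ and $S'$ as twisted complexes over $\Z$, and let
\[ T=\mathrm{Cone}\big(\hom(S,S')\otimes S\to S'\big). \]
Over a field, the twist by a sphere is fully faithful on the compact Fukaya category \cite[Sec.~5]{Se}. So $S$, $S'$ and $T$ all have endomorphism algebra $H^*(S^2;\F_p)$ over $\F_p$, and Lem.~\ref{rigid} applies to each of them.

Suppose $HF^*(S,S';\Z)$ has $p$-torsion. Then there is a homogeneous class $c\in HF^*(S,S';\F_p)$ which is not the reduction of an integral class. We claim that composition with $c$,
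\begin{equation}\label{inj}
\Hom^*(\Delta_a,S;\F_p)\to\Hom^*(\Delta_a,S';\F_p),
\end{equation}
is injective for every $a$.

Suppose $x\ne0$ lies in the kernel. By the exact triangle, $c\otimes x$ is the image of a class in $\Hom^*(\Delta_a,T;\F_p)$. That class lifts to $\Z$, because $\Hom^*(\Delta_a,T)$ has no $p$-torsion. So $c\otimes x$ lifts to an integral class of $\hom(S,S')\otimes\hom(\Delta_a,S)$. But $\Hom^*(\Delta_a,S)$ has no $p$-torsion either, so some integral chain map from $\hom(\Delta_a,S)$ to a shift of $\Z$ takes the value $1\in\F_p$ on $x$. Applying it gives an integral lift of $c$, a contradiction.

By Poincar\'e duality, $HF^*(S',S)$ and $HF^*(S,S')$ have the same dimension over every field. So the former also has $p$-torsion, and there are injections in the direction opposite to \eqref{inj}. Hence \eqref{inj} is bijective for all $a$. As the thimbles generate, $c$ is an isomorphism between $S$ and a shift of $S'$ over $\F_p$. Then $HF^*(S,S';\F_p)$ lies in a single parity. This is impossible, since $p$-torsion contributes to both parities.

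Now allow discs, and suppose first that their boundaries are disjoint. Attach Weinstein handles along the boundaries to close the discs up to spheres. This creates no intersection points, and no new Floer strips by the maximum principle \cite[Lem.~7.2]{AS}. So the Floer cohomology is torsion-free. Wrapped Floer cohomology is a direct limit of such groups, taken over positive isotopies of the first Lagrangian, and is therefore torsion-free too.
\end{proof}

\subsection{Brill--Noether loci on the projective plane}

\begin{proof}[Proof of Cor.~\ref{BN}]
Take the Lefschetz fibration $x+y+1/xy$ on $(\mathbb{C}^*)^2$, with an exact symplectic form and the $\Z$-grading defined by $dx\wedge dy/xy$. By \cite{AKO}, its directed category over $\mathbb C$ is that of the full exceptional collection $(\Omega^2(2),\Omega^1(1),\mathcal{O}_{\mathbb{P}^2})$. In our numbering $V_1$ corresponds to $\mathcal{O}_{\mathbb{P}^2}$. Thus $M(W)_{\mathbb C}$ parametrises a family of complexes $E$ on $\mathbb{P}^2$, all with $H^*(E)=W_1\otimes\mathbb C$.

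The locus where $E$ is a stable sheaf with the given Chern character is open in $M(W)_{\mathbb C}$, and maps to the moduli space. By Beilinson's resolution, $W$ is determined by the cohomology of $E$, $E(-1)$ and $E(-2)$. Since the stable sheaves in question form a bounded family, only finitely many $W$ occur. The Brill--Noether locus is therefore a finite union of such images, namely those with $\operatorname{rank}W_1^0\ge r$. Each of its irreducible components is dominated by an open subset of a component of some $M(W)_{\mathbb C}$, and is unirational by Thm.~\ref{main}(iii).
\end{proof}

\end{document}
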